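\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setting}[thm]{Setting}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\vv}{\mathfrak{v}}
\DeclareMathOperator{\cl}{cl}
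\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\asdim}{asdim}

\begin{document}

\title[Sublinear growth of commutator length]{Sublinear growth of commutator length in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a perfect group. If its stable commutator length $\scl_G$ does not vanish, then its commutator length $\cl_G$ is unbounded. We prove that the converse fails for finitely presented groups. Given $0<p<q<1$, we construct a finitely presented perfect group $G$ such that $\cl_G(g^n)=O(n^q)$ for every $g\in G$, while $\cl_G(s^n)$ grows at least like $n^p$ for some $s\in G$. This solves two problems of Burago, Ivanov and Polterovich. It also gives a finitely presented group that violates the bq-dichotomy of Brandenbursky, Gal, K\k{e}dra and Marcinkowski.

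For the lower bound we treat $(G,\cl_G)$ as a coarse group, following Kawasaki, Kimura, Maruyama, Matsushita and Mimura. Every real quasimorphism on $G$ is bounded. Nevertheless, the evaluation map of an infinite family of real quasimorphisms on an auxiliary group yields an unbounded coarse homomorphism from $G$ to $L^p[0,1]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Digest of the main result}

Let $G$ be a group. The \emph{commutator length} $\cl_G(g)$ of $g\in[G,G]$ is the least number of commutators whose product is $g$. The \emph{stable commutator length} is $\scl_G(g)=\lim_{n\to\infty}\cl_G(g^n)/n$. A function $\phi\colon G\to\RR$ is a \emph{quasimorphism} if its \emph{defect} $\sup_{g,h}|\phi(g)+\phi(h)-\phi(gh)|$ is finite. We write $\mathrm{Q}(G)$ for the space of \emph{homogeneous} quasimorphisms, that is, those with $\phi(g^n)=n\phi(g)$ for all $g\in G$ and $n\in\ZZ$. Bavard's duality theorem \cite{Bavard} (see also \cite{Calegari}) says that for $g\in[G,G]$,
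\begin{equation}\label{eq=Bavard}
2\scl_G(g)=\sup\{|\phi(g)|\mid \phi\in\mathrm{Q}(G)\text{ has defect at most }1\}.
\end{equation}

Real quasimorphisms are the usual tool for proving that $\cl_G$ is unbounded. By \eqref{eq=Bavard}, this tool is unavailable when $\scl_G\equiv0$. Burago, Ivanov and Polterovich asked whether unboundedness can still occur in that case for a finitely presented group. They call a group \emph{unbounded} if it has a bi-invariant metric of infinite diameter.

\begin{problem}[{\cite[Subsection~1.2.4]{BIP}}]\label{prob=BIP}
\leavevmode
\begin{enumerate}
\item Is there a finitely presented group $G$ with finite abelianization such that $\cl_G$ is unbounded and $\scl_G\equiv0$?
\item Is there an unbounded finitely presented group on which every quasimorphism is bounded?
\end{enumerate}
\end{problem}

We answer both questions affirmatively. Moreover, the growth of commutator length along a cyclic subgroup can be close to any prescribed sublinear power.

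\begin{thm}[special case of Theorem~\ref{mthm=main}]\label{thm=digest}
Let $0<p<q<1$. There exist a finitely presented perfect group $G$, an element $s\in G$ and $c,c'>0$ such that $\scl_G\equiv0$, every real quasimorphism on $G$ is bounded, and
\[
c\,n^p\leq\cl_G(s^n)\leq c'n^q\qquad\text{for every }n\in\NN.
\]
\end{thm}

\subsection{Background and earlier work}

The closest earlier result is due to Muranov \cite{Muranov}. He constructed a finitely generated simple group on which $\cl$ is unbounded along some cyclic subgroups, while the stabilization of every conjugation-invariant norm vanishes. Coulon, Fournier-Facio and Ho \cite{CFH} extended this from commutators to other words. These groups are limits of infinite sequences of small cancellation quotients, in which the elements are treated one after another. This method does not give finite presentations. Finitely presented simple groups with unbounded $\cl$ were found by Caprace and Fujiwara \cite{CF}, but there the unboundedness comes from real quasimorphisms.

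Brandenbursky, Gal, K\k{e}dra and Marcinkowski \cite{BGKM} studied the conjugation-invariant word norm of a finitely generated group. This is the word norm for the set of all conjugates of the elements of a finite symmetric generating set. They say that the group satisfies the \emph{bq-dichotomy} if each cyclic subgroup is either bounded in this norm or detected by a homogeneous quasimorphism. They proved the dichotomy for many groups, observed that Muranov's group violates it, and noted that they knew no finitely presented example. Our groups are such examples (Corollary~\ref{cor=bq}).

\subsection{The coarse group viewpoint}\label{subsec=coarse}

The formula $d_{\cl_G}(g,h)=\cl_G(g^{-1}h)$ defines a bi-invariant metric on $[G,G]$, whose large scale geometry was studied by Calegari and Zhuang \cite{CZ}. Kawasaki, Kimura, Maruyama, Matsushita and Mimura \cite{KKMMM} regard $[G,G]$, with this metric or its stable and mixed variants, as a coarse group in the sense of Leitner and Vigolo \cite{LV}. Two devices from \cite{KKMMM} have analogues in our proofs.

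The first is the \emph{evaluation map} $g\mapsto(\nu_1(g),\dots,\nu_\ell(g))$ of a family of invariant quasimorphisms, viewed as a single coarse homomorphism to $(\RR^\ell,\|\cdot\|_1)$. A normed target cannot help with Problem~\ref{prob=BIP}: an unbounded coarse homomorphism to a normed space gives an unbounded real quasimorphism. We therefore take infinitely many quasimorphisms, and we place the evaluation map in $L^p[0,1]$ with $p<1$. This space has no non-zero continuous linear functional \cite{Day}. The resulting map will be invariant under a certain endomorphism, although its real coordinates are not.

The second device is the family $\prod_j[a_j,b_j^n]$. It is coarsely additive in $n$ for a finer commutator metric and bounded for a coarser one. We use a similar family, the set of all $[t,y]$ with $t$ fixed, to prove the upper bound for all elements of $G$ (Lemma~\ref{lem=growth}).

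\section{Main results and outlined proofs}

\subsection{Main theorems}

A \emph{conjugation-invariant norm} on a group is the distance to the identity in a bi-invariant metric.

\begin{mthm}[sublinear commutator length]\label{mthm=main}
Let $S$ be a finitely presented perfect group, and let $0<p<q<1$. Then $S$ embeds in a finitely presented perfect group $G$ with the following properties.
\begin{enumerate}
\item For every $g\in G$, we have $\cl_G(g^n)=O(n^q)$ as $n\to\infty$.
\item For every $s\in S$, we have $\cl_G(s)\geq\frac1{30}\bigl(2\scl_S(s)\bigr)^p$.
\item Every conjugation-invariant norm on $G$ is at most a constant multiple of $\cl_G$.
\end{enumerate}
\end{mthm}

Item (2) comes from an extension theorem. We give $L^p=L^p[0,1]$ the subadditive functional $\|f\|=\int_0^1|f|^p$, and we identify $\RR$ with the constant functions.

\begin{mthm}[extension with values in $L^p$]\label{mthm=ext}
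The group $G$ in Theorem~\ref{mthm=main} can be chosen so that the following also holds. Every $\phi\in\mathrm{Q}(S)$ of defect at most $1$ extends to a map $\hat\nu\colon G\to L^p$ such that
\[
\|\hat\nu(g)+\hat\nu(h)-\hat\nu(gh)\|\leq5\qquad\text{for all }g,h\in G.
\]
\end{mthm}

\subsection{Applications}

In the next two statements, $G$ is the group of Theorem~\ref{mthm=main} for $S=\Alt(5)\ast\Alt(5)$.

\begin{cor}[failure of the bq-dichotomy]\label{cor=bq}
The stabilization of every conjugation-invariant norm on $G$ vanishes. However, $G$ has a cyclic subgroup that is unbounded in the conjugation-invariant word norm. In particular, $G$ violates the bq-dichotomy.
\end{cor}

For a perfect group $H$, it is shown in \cite{KKMMM} that $\asdim(H,d_{\cl_H})\geq\dim\mathrm{Q}(H)$. The gap in this inequality can be infinite for a finitely presented group.

\begin{cor}[asymptotic dimension]\label{cor=asdim}
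We have $\mathrm{Q}(G)=0$ and $\asdim(G,d_{\cl_G})=\infty$.
\end{cor}

\subsection{Outline of the proofs}

We construct a functor $\FF$ from groups to groups, together with natural embeddings $\theta_H\colon H\to\FF(H)$. The proofs consist of four steps.

\begin{itemize}[leftmargin=4.5em]
\item[\underline{Step~1}.] Show that $\theta_H$ compresses powers: $\cl_{\FF(H)}(\theta_H(h)^M)\leq m\cl_H(h)+4mM$, for fixed integers $m$ and $M$ with $m\leq M^q$.
\item[\underline{Step~2}.] Find a group $U$ with $U\cong\FF(U)$.
\item[\underline{Step~3}.] Show that a sum of $m$ quasimorphisms on $H$, with values in a $p$-normed space and each of defect at most $1/m$, extends to $\FF(H)$ with defect at most $1$.
\item[\underline{Step~4}.] Iterate Step~3 to obtain a $\theta_U$-invariant map $\nu\colon U\to L^p$. Then pass to a finitely presented group in which $\theta$ becomes a conjugation.
\end{itemize}

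Step~3 is the main step. It is applied infinitely many times, so the defect must not increase at all. Steps~1 and~3 are compatible because multiplication by $M$ costs only a factor $M^p$ in a $p$-normed space, and we can take $m$ much larger than $M^p$ but smaller than $M^q$. The use of a self-embedding to reach a finite presentation, as in Step~4, is a known device; see for instance \cite{BDM,OS,FLM}.

\medskip
\noindent\textbf{Organization of the paper:}
Section~\ref{sec=pre} contains preliminaries. Steps~1 and~2 are carried out in Section~\ref{sec=functor}, and Step~3 in Section~\ref{sec=extension}. The map $\nu$ is built in Section~\ref{sec=nu}. The main theorems are proved in Section~\ref{sec=proofs}, and their consequences in Section~\ref{sec=appl}.

\medskip
\noindent\textbf{Notation and conventions:}
We write $[g,h]=ghg^{-1}h^{-1}$ and $\NN=\{1,2,\dots\}$. The identity element of a group is $1$. The group $S$ and the exponents $p<q$ of Theorem~\ref{mthm=main} are fixed throughout.

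\section{Preliminaries}\label{sec=pre}

\subsection{Quasimorphisms with values in $p$-normed spaces}

\begin{defn}
A \emph{$p$-normed space} is a real vector space $Z$ with a function $\|\cdot\|$ that is positive away from $0$ and satisfies $\|z+z'\|\leq\|z\|+\|z'\|$ and $\|az\|=|a|^p\|z\|$ for $a\in\RR$. For a group $H$ and a map $\psi\colon H\to Z$, the \emph{defect} is
\[
\DD(\psi)=\sup_{g,h\in H}\|\psi(g)+\psi(h)-\psi(gh)\|.
\]
We call $\psi$ \emph{odd} if $\psi(h^{-1})=-\psi(h)$ for all $h\in H$.
\end{defn}

The space $L^p$ is a complete $p$-normed space. For a set $Y$ and an antisymmetric function $b\colon Y\times Y\to Z$, put
\[
\delta b(x,y,z)=b(x,y)+b(y,z)+b(z,x).
\]
This expression is alternating in $x,y,z$. The formula $b(x,y)=\psi(x^{-1}y)$ identifies odd maps on $H$ with left-invariant antisymmetric functions on $H\times H$. Under this identification, $\DD(\psi)=\sup\|\delta b\|$.

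\begin{lem}\label{lem=cl}
Let $\psi\colon H\to Z$ have finite defect and satisfy $\psi(1)=0$. Then $\|\psi(h)\|\leq6\DD(\psi)\cl_H(h)$ for every $h\in[H,H]$.
\end{lem}

\begin{proof}
We have $\|\psi(g)+\psi(g^{-1})\|\leq\DD(\psi)$. Hence $\|\psi\|\leq5\DD(\psi)$ on commutators. On a product of $\ell\geq1$ commutators, $\|\psi\|\leq(5\ell+\ell-1)\DD(\psi)$.
\end{proof}

\subsection{Sums along trees}

The following median argument is standard for normed targets; compare \cite{Rolli,BBFIPP}.

Let $\TT$ be a tree. Suppose that each vertex $\vv$ carries an antisymmetric $Z$-valued function $b_\vv$ on pairs of neighbors of $\vv$. Call $\vv$ \emph{passive} if $b_\vv=0$. For vertices $x,y$ joined by the geodesic $x=x_0,x_1,\dots,x_n=y$, set
\begin{equation}\label{eq=treesum}
b(x,y)=\sum_{0<j<n}b_{x_j}(x_{j-1},x_{j+1}).
\end{equation}
This function is antisymmetric.

\begin{lem}\label{lem=tree}
Let $x,y,z$ be passive vertices with median $\vv$. If $\vv$ is passive, then $\delta b(x,y,z)=0$. Otherwise $\delta b(x,y,z)=\delta b_\vv(x',y',z')$, where $x',y',z'$ are the neighbors of $\vv$ in the directions of $x,y,z$.
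\end{lem}

\begin{proof}
Consider a non-passive vertex, other than $\vv$, of the tripod spanned by $x,y,z$. It is an interior vertex of one leg. Two of the three geodesics pass through it, in opposite directions, so its contributions cancel. Only the contributions of $\vv$ remain.
\end{proof}

\begin{exa}[free products]\label{exa=free}
Let $\Gamma$ be the free product of groups $F_a$, and let $\psi_a\colon F_a\to Z$ be odd maps. The \emph{tree of $\Gamma$} has as vertices the elements $g\in\Gamma$ and the cosets $gF_a$ (labeled by $a$). The vertex $g$ is joined to $gF_a$ for every $a$. Declare the elements of $\Gamma$ passive, and put $b_{gF_a}(x,y)=\psi_a(x^{-1}y)$. Then \eqref{eq=treesum} is $\Gamma$-invariant, so it defines an odd map on $\Gamma$ that extends every $\psi_a$. We call it the \emph{free sum} of the $\psi_a$. By Lemma~\ref{lem=tree}, its defect is at most $\sup_a\DD(\psi_a)$.
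\end{exa}

\subsection{A wreath product}

Let $T$ be Thompson's group of the circle, acting on $X=\ZZ[1/2]/\ZZ$. We use the following facts from \cite{CFP}. The group $T$ is finitely presented, simple and transitive on $X$. The stabilizer of $0$ is Thompson's group $F$. It is finitely generated, and for each $n$ it acts transitively on increasing $n$-tuples of dyadic points of $(0,1)$.

For a group $H$, put $W(H)=\bigl(\bigoplus_XH\bigr)\rtimes T$. We identify $H$ with the summand at $1/4$. By Cornulier's theorem \cite[Theorem~1.1]{Cornulier}, a permutational wreath product of two finitely presented groups is finitely presented if the point stabilizers are finitely generated and there are finitely many orbits of pairs. Hence $W(H)$ is finitely presented if $H$ is.

Fix $\sigma\in T$ supported in $[0,1/2]$ such that the $\sigma$-orbit of $1/4$ is infinite. Let $\sigma'\in T$ be the rotation by $1/2$. The next lemma is a case of the displacement argument in \cite[Section~2]{BIP}.

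\begin{lem}\label{lem=displace}
In $W(H)$, every $h\in[H,H]$ is a product of two commutators. It is also a product of six conjugates of $\sigma^{\pm1}$ and $\sigma'^{\pm1}$.
\end{lem}

\begin{proof}
Number the $\sigma$-orbit of $1/4$ by $\ZZ$, so that $1/4$ has number $1$ and $\sigma(x_j)_j\sigma^{-1}=(x_{j+1})_j$. Write $h=c_1\cdots c_\ell$ with commutators $c_j$. Let $y$ have the entries $y_j=c_j$ for $1\leq j\leq\ell$. Let $x$ have the entries $x_j=(c_j\cdots c_\ell)^{-1}$ for $2\leq j\leq\ell$. All other entries are trivial. Then
\[
xyx^{-1}[x,\sigma]=(x_jy_jx_{j+1}^{-1})_j=h.
\]
We have $y=[y',y'']$ for some $y',y''$ supported on the orbit. Since $\sigma'$ moves the orbit off itself, we also have $y=[[y',\sigma'],y'']$. Both assertions follow.
\end{proof}

\section{Construction of the functor $\FF$}\label{sec=functor}

\subsection{The construction}

\begin{setting}\label{setting=par}
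For an even $J\in\NN$, put $M=2^J$ and $w=2\sum_{j=0}^{J-1}2^{jp}$. Then $w\leq2M^p/(2^p-1)$. Since $p<q$, we can fix $J$ and an even integer $m$ such that
\[
26(w+1)\leq m\leq M^q.
\]
Put $\varepsilon=(w+1)/m$, so that $\varepsilon\leq1/26$. Let $I=I_1\sqcup I_2$ with $|I_1|=|I_2|=m/2$. For $i\in I$, put $V_{i,0}=\{i\}$, and take two-element sets $V_{i,1},\dots,V_{i,J}$. All the sets $V_{i,j}$ are pairwise disjoint. Put $V_i=\bigcup_{j=1}^JV_{i,j}$ and $V=\bigcup_{i\in I}V_i$.
\end{setting}

We keep this setting for the rest of the paper. Let $H$ be a group. For $u\in I\cup V$, let $H_u$ be a copy of $H$, and let $h_u\in H_u$ be the copy of $h\in H$. Set $B_\alpha=\prod_{i\in I_\alpha}H_i$ for $\alpha\in\{1,2\}$, and $C_i=\prod_{v\in V_i}H_v$ for $i\in I$. Define
\[
\Gamma_1=B_1\ast\Bigl(\mathop{\ast}_{i\in I_2}C_i\Bigr),\qquad
\Gamma_2=B_2\ast\Bigl(\mathop{\ast}_{i\in I_1}C_i\Bigr),\qquad
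P=\Gamma_1\times\Gamma_2.
\]
Note that $H_i$ and $C_i$ lie in different direct factors of $P$. Hence, for fixed $i$, the groups $H_u$ with $u\in\{i\}\cup V_i$ commute with each other. The groups $H_i$ with $i\in I$ also commute with each other. So the formulas
\[
\theta_H(h)=\prod_{i\in I}h_i,\qquad
e_v(h)=h_v\prod_{u\in V_{i,j-1}}h_u\quad(v\in V_{i,j},\ j\geq1)
\]
define injective homomorphisms $H\to P$. Put $E_v=e_v(H)$. If $V_{i,1}=\{v,v'\}$, then
\begin{equation}\label{eq=comm}
[e_v(h),e_{v'}(h')]=[h,h']_i\qquad\text{for all }h,h'\in H.
\end{equation}

\begin{defn}[the functor $\FF$]\label{defn=F}
For $v\in V$, let $W_v$ be a copy of $W(H)$. Let $P^+$ be the fundamental group of the star-shaped tree of groups with center $P$ and leaves $W_v$, in which $e_v(h)\in P$ is identified with $h\in H\leq W_v$. We set
\[
\FF(H)=P^+\ast S.
\]
\end{defn}

Clearly $\FF$ is a functor, and $\theta_H\colon H\to\FF(H)$ is injective and natural in $H$. If $H$ is finitely presented, then so is $\FF(H)$.

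\subsection{Compression of powers}

The following proposition is Step~1.

\begin{prop}\label{prop=compress}
For every $h\in[H,H]$, we have
\[
\cl_{\FF(H)}(\theta_H(h)^M)\leq m\cl_H(h)+4mM.
\]
\end{prop}

\begin{proof}
Fix $i\in I$, and work in the abelian group generated by the $h_u$ with $u\in\{i\}\cup V_i$. Put $z_j=\prod_{u\in V_{i,j}}h_u$ for $j\geq0$, and $f_j=\prod_{v\in V_{i,j}}e_v(h)$ for $j\geq1$. Then $z_j=z_{j-1}^{-2}f_j$. Since $z_0=h_i$ and $J$ is even, we obtain
\[
z_J=h_i^M\prod_{j=1}^Jf_j^{(-2)^{J-j}}.
\]
So $h_i^M$ is the product of $z_J$ and fewer than $2M$ elements of the form $e_v(h)^{\pm1}$. The element $z_J$ is the image of $h$ under a homomorphism $H\to\FF(H)$. Each $e_v(h)$ is a product of two commutators, by Lemma~\ref{lem=displace}. Hence $\cl_{\FF(H)}(h_i^M)\leq\cl_H(h)+4M$. Finally, $\theta_H(h)^M=\prod_{i\in I}h_i^M$.
\end{proof}

\subsection{A fixed point of $\FF$}

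Put $A=S\times T$ and $r=2|V|+1$. Let $\Lambda_0$ be the free product of $r$ copies of $A$. The groups $A$ and $\Lambda_0$ are finitely presented and perfect. A \emph{marked group} is a group $H$ with a surjection $\Lambda_0\to H$. Equivalently, it is a group with homomorphisms $\iota_1,\dots,\iota_r\colon A\to H$ whose images generate it.

Fix distinct points $\xi_1,\dots,\xi_r\in X$. For a marked group $H$, we have two homomorphisms $A\to W(H)$. One is the projection onto $T$. The other, $\eta$, sends $a$ to the element whose entry at $\xi_j$ is $\iota_j(a)$ for each $j$, and whose other entries are trivial. Take these two homomorphisms in every $W_v$, and add the projection $A\to S$. Listed in a fixed order, these $r$ homomorphisms define a homomorphism
\[
\mu_H\colon\Lambda_0\to\FF(H).
\]

\begin{lem}\label{lem=generate}
For every marked group $H$, the map $\mu_H$ is surjective.
\end{lem}

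\begin{proof}
We first show that $T$ and $\eta(A)$ generate $W(H)$, by the argument of Neumann and Neumann \cite{NN}. Given $j$, choose $\tau\in T$ that fixes $\xi_j$ and moves the other $r-1$ points out of $\{\xi_1,\dots,\xi_r\}$. The element $[\eta(a),\tau\eta(a')\tau^{-1}]$ has the entry $\iota_j([a,a'])$ at $\xi_j$ and is trivial elsewhere. Since $A$ is perfect, we obtain all of $\iota_j(A)$ at $\xi_j$. By transitivity we obtain it at every point of $X$. This proves the claim.

So the image of $\mu_H$ contains $S$ and every $W_v$, and hence every $E_v$. Since $H$ is perfect, \eqref{eq=comm} shows that the image contains every $H_i$. By the definition of $e_v$ and induction on $j$, it contains $H_v$ for every $v\in V_{i,j}$.
\end{proof}

The next proposition is Step~2.

\begin{prop}\label{prop=fixed}
There exists a marked group $\varpi\colon\Lambda_0\to U$ with $\ker\mu_U=\ker\varpi$.
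\end{prop}

\begin{proof}
For a normal subgroup $R$ of $\Lambda_0$, put $\kappa(R)=\ker\mu_{\Lambda_0/R}$. If $R\leq R'$, then $\mu_{\Lambda_0/R'}$ is the composition of $\mu_{\Lambda_0/R}$ with $\FF(\Lambda_0/R)\to\FF(\Lambda_0/R')$. Hence $\kappa(R)\leq\kappa(R')$. The normal subgroups of $\Lambda_0$ form a complete lattice. By the Knaster--Tarski theorem \cite{Tarski}, every monotone self-map of a complete lattice has a fixed point. Take $U=\Lambda_0/R$ with $\kappa(R)=R$.
\end{proof}

\begin{setting}\label{setting=U}
Fix $U$ as in Proposition~\ref{prop=fixed}. By Lemma~\ref{lem=generate}, we may identify $\FF(U)$ with $U$ so that $\mu_U=\varpi$. Then $U$ is a perfect group containing $S$, and $\theta=\theta_U$ is an injective endomorphism of $U$.
\end{setting}

\section{Extension theorem without loss of defect}\label{sec=extension}

\subsection{The statement}

The following theorem is Step~3.

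\begin{thm}[extension without loss of defect]\label{thm=ext}
Let $H$ be a group. To any $p$-normed space $Z$ and any odd maps $\psi_i\colon H\to Z$ \textup{(}$i\in I$\textup{)} and $\psi_S\colon S\to Z$, one can assign an odd map
\[
\Psi=\Ext((\psi_i)_{i\in I},\psi_S)\colon\FF(H)\to Z
\]
so that the following hold.
\begin{enumerate}
\item For each $g\in\FF(H)$, the value $\Psi(g)$ is a finite real linear combination of values of the $\psi_i$ and $\psi_S$. The coefficients and the arguments depend only on $g$.
\item We have $\Psi\circ\theta_H=\sum_{i\in I}\psi_i$ and $\Psi|_S=\psi_S$.
\item If $\DD(\psi_i)\leq1/m$ for all $i$ and $\DD(\psi_S)\leq1$, then $\DD(\Psi)\leq1$.
\end{enumerate}
\end{thm}

In this section, the definitions make sense for arbitrary odd maps. All estimates are made under the assumptions of (3).

\subsection{The map on $P$}

Put $a_i=1$ for $i\in I$, and $a_v=-(-2)^{j-1}$ for $v\in V_{i,j}$ with $j\geq1$. Then $\sum_{u\in V_{i,j}}a_u=(-2)^j$ for every $j\geq0$. Hence
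\begin{equation}\label{eq=coeff}
a_v+\sum_{u\in V_{i,j-1}}a_u=0\quad(v\in V_{i,j},\ j\geq1),\qquad\sum_{v\in V_i}|a_v|^p=w.
\end{equation}
For $u\in\{i\}\cup V_i$, equip $H_u$ with the odd map $a_u\psi_i$. Equip each of the direct products $B_\alpha$ and $C_i$ with the sum of the maps on its factors. The defect is at most $1/2$ on $B_\alpha$, and at most $w/m\leq\varepsilon$ on $C_i$.

Equip $\Gamma_\alpha$ with the free sum of these maps. Let $\TT_\alpha$ be the tree of $\Gamma_\alpha$, and let $b_\alpha$ be the corresponding antisymmetric function (Example~\ref{exa=free}). On triples of elements of $\Gamma_\alpha$, we have
\begin{equation}\label{eq=half}
\|\delta b_\alpha\|\leq1/2.
\end{equation}
For $x=(x_1,x_2)$ and $x'=(x_1',x_2')$ in $P$, put
\[
b(x,x')=b_1(x_1,x_1')+b_2(x_2,x_2').
\]
Then $b$ is $P$-invariant and antisymmetric, $\|\delta b\|\leq1$, and
\begin{equation}\label{eq=theta}
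b(1,\theta_H(h))=\sum_{i\in I}\psi_i(h).
\end{equation}

\begin{lem}\label{lem=thin}
Let $x,x',x''\in P$ with $x^{-1}x'\in E_v$ for some $v\in V$. Then $\|b(x,x'')-b(x',x'')\|\leq\varepsilon$.
\end{lem}

\begin{proof}
By \eqref{eq=coeff}, $b(x,x')=0$. So we must bound $\|\delta b(x,x',x'')\|$. Let $v\in V_i$. By symmetry we may assume $i\in I_1$, so that $x_1^{-1}x_1'\in H_i$ and $x_2^{-1}x_2'\in C_i$.

The median of $x_2,x_2',x_2''$ in $\TT_2$ is $x_2$, $x_2'$ or $x_2C_i$. By Lemma~\ref{lem=tree}, $\|\delta b_2(x_2,x_2',x_2'')\|\leq w/m$.

The median of $x_1,x_1',x_1''$ in $\TT_1$ is $x_1$, $x_1'$ or $x_1B_1$. In the first two cases $\delta b_1(x_1,x_1',x_1'')=0$. In the last case it is a sum of one term for each factor of $B_1$. The elements $x_1$ and $x_1'$ differ only in the factor $H_i$, so all other terms vanish. Thus $\|\delta b_1(x_1,x_1',x_1'')\|\leq1/m$. The two bounds add up to $\varepsilon$.
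\end{proof}

\subsection{Coning off the subgroups $E_v$}

Consider the $P$-set
\[
Y=P\sqcup\bigsqcup_{v\in V}P/E_v.
\]
We call the elements of $P$ \emph{points} and the other elements of $Y$ \emph{cones}. Each $y\in Y$ determines a subset of $P$, either a singleton or a coset. We write $x\in y$ for membership in this subset.

Let $y=xE_v$ be a cone with $v\in V_i$, and let $\alpha$ be the index with $C_i\leq\Gamma_\alpha$. The vertex $x_\alpha C_i$ of $\TT_\alpha$ does not depend on the choice of $x\in y$. We call it the \emph{block} of $y$. Two elements of $Y$ are \emph{parallel} if both are cones and they have the same block, in the same tree.

\begin{defn}[projections]\label{defn=proj}
Let $y,y'\in Y$ be non-parallel. We define a point $\pi_y(y')\in y$. If $y$ is a point, put $\pi_y(y')=y$.

Suppose that $y=xE_v$ is a cone with block $\vv=x_\alpha C_i$. The image of $y'$ in $\Gamma_\alpha$ is either a single element, or it consists of neighbors of one vertex different from $\vv$. In the latter case, that vertex is the block of $y'$ or a coset of $B_\alpha$. Hence the image of $y'$ lies in one component of $\TT_\alpha\setminus\{\vv\}$. Let $\zeta\in x_\alpha C_i$ be the neighbor of $\vv$ in this component. Since $E_v$ projects isomorphically onto $H_v$, there is exactly one $x^\ast\in y$ for which $(x^\ast_\alpha)^{-1}\zeta\in C_i$ has trivial $H_v$-coordinate. Put $\pi_y(y')=x^\ast$.
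\end{defn}

The projections are $P$-equivariant. For non-parallel $y,y'$, we set
\[
\beta(y,y')=b(\pi_y(y'),\pi_{y'}(y)).
\]
In each $P$-orbit of ordered parallel pairs, choose a pair $(y,y')$ and points $x\in y$, $x'\in y'$. These choices are made once, independently of $Z$ and the $\psi_i$. Let $\beta_0$ take the constant value $b(x,x')$ on this orbit. For parallel $y,y'$, we set
\[
\beta(y,y')=\tfrac12\bigl(\beta_0(y,y')-\beta_0(y',y)\bigr).
\]
Then $\beta\colon Y\times Y\to Z$ is $P$-invariant and antisymmetric, and it extends $b$.

By Lemma~\ref{lem=thin}, any two values $b(x,x')$ with $x\in y$ and $x'\in y'$ are within $2\varepsilon$ of each other. The value $\beta(y,y')$ is one such value or the mean of two. Therefore
\begin{equation}\label{eq=close}
\|\beta(y,y')-b(x,x')\|\leq4\varepsilon\qquad\text{for all }x\in y,\ x'\in y'.
\end{equation}

The next lemma is the reason for splitting $I$ into two halves. Whenever the errors \eqref{eq=close} appear, one of the two trees contributes much less than $1/2$.

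\begin{lem}\label{lem=cone}
For all $y,y',y''\in Y$, we have $\|\delta\beta(y,y',y'')\|\leq1$.
\end{lem}

\begin{proof}
Suppose first that no two of $y,y',y''$ are parallel, and that
\[
\pi_y(y')=\pi_y(y''),\qquad\pi_{y'}(y)=\pi_{y'}(y''),\qquad\pi_{y''}(y)=\pi_{y''}(y').
\]
Then $\delta\beta(y,y',y'')$ is the value of $\delta b$ at these three points, so its norm is at most $1$.

Otherwise, after permuting $y,y',y''$, the element $y$ is a cone with some block $\vv$ in $\TT_\alpha$, and one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $y'$ is parallel to $y$;
\item neither $y'$ nor $y''$ is parallel to $y$, and $\pi_y(y')\neq\pi_y(y'')$.
\end{enumerate}
Take any $x\in y$, $x'\in y'$ and $x''\in y''$. The vertex $x_\alpha$ is a neighbor of $\vv$. In case (a), so is $x'_\alpha$. Then the median of $x_\alpha,x_\alpha',x_\alpha''$ is $x_\alpha$, $x_\alpha'$ or $\vv$. In case (b), the vertices $x'_\alpha$ and $x''_\alpha$ lie in different components of $\TT_\alpha\setminus\{\vv\}$. The geodesic between them passes through $\vv$, so the median is $x_\alpha$ or $\vv$.

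Since $\vv$ is a coset of some $C_i$, Lemma~\ref{lem=tree} gives $\|\delta b_\alpha(x_\alpha,x'_\alpha,x''_\alpha)\|\leq\varepsilon$ in both cases. We apply \eqref{eq=half} to the other coordinate and \eqref{eq=close} to the three sides. This yields
\[
\|\delta\beta(y,y',y'')\|\leq\|\delta b(x,x',x'')\|+12\varepsilon\leq\tfrac12+13\varepsilon\leq1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm=ext}}

\begin{proof}[Proof of Theorem~\ref{thm=ext}]
Take the Bass--Serre tree of the splitting of $P^+$ in Definition~\ref{defn=F}. Its vertices are the cosets $gP$ and $gW_v$, and its edges are the cosets $gE_v$. For every $g\in P^+$, attach a new leaf $g$ to the vertex $gP$. The neighbors of the vertex $P$ then form the $P$-set $Y$.

Give the vertex $P$ the function $\beta$, and transport it to every vertex $gP$ by the action of $P^+$. This is well defined because $\beta$ is $P$-invariant. Declare all other vertices passive. The sum \eqref{eq=treesum}, restricted to the new leaves, is $P^+$-invariant and antisymmetric. So it defines an odd map $\psi^+\colon P^+\to Z$. By Lemmas~\ref{lem=tree} and~\ref{lem=cone}, $\DD(\psi^+)\leq1$. For $x\in P$, we have $\psi^+(x)=\beta(1,x)=b(1,x)$.

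Let $\Psi$ be the free sum of $\psi^+$ and $\psi_S$. Item (3) follows from Example~\ref{exa=free}, and (2) follows from \eqref{eq=theta}. Item (1) holds because every step is a fixed finite linear formula. Indeed, the trees, the projections and the chosen representatives do not depend on the given maps.
\end{proof}

\section{Construction of $\nu$}\label{sec=nu}

We now build the evaluation map described in Subsection~\ref{subsec=coarse}.

\begin{thm}[invariant evaluation map]\label{thm=nu}
Assume Setting~\ref{setting=U}. Let $\phi\in\mathrm{Q}(S)$ have defect at most $1$. Then there exists an odd map $\nu\colon U\to L^p$ such that
\[
\DD(\nu)\leq1,\qquad\nu\circ\theta=\nu,\qquad\nu|_S=\phi.
\]
\end{thm}

\begin{proof}
Let $I^\ast$ be the set of finite words in the alphabet $I$. We define odd functions $\psi_\omega\colon U\to\RR$ for $\omega\in I^\ast$, by induction on the length $|\omega|$. We use Theorem~\ref{thm=ext} with $H=U$, recalling that $\FF(U)=U$. Put $\psi_\emptyset=\Ext((0)_{i\in I},\phi)$. Let $\psi_{i\omega}$ be the extension of the data that equal $\psi_\omega$ at the index $i$, and $0$ at all other indices and on $S$. By Theorem~\ref{thm=ext}~(2),
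\begin{equation}\label{eq=shift}
\psi_\emptyset\circ\theta=0,\qquad\psi_{i\omega}\circ\theta=\psi_\omega,\qquad
\psi_\emptyset|_S=\phi,\qquad\psi_{i\omega}|_S=0.
\end{equation}

Let $Z$ be the real vector space with basis $(\mathbf e_\omega)_{\omega\in I^\ast}$ and with the $p$-norm
\[
\Bigl\|\sum_\omega z_\omega\mathbf e_\omega\Bigr\|=\sum_\omega m^{-|\omega|}|z_\omega|^p.
\]
The linear map $R_i\colon\mathbf e_\omega\mapsto\mathbf e_{i\omega}$ multiplies this $p$-norm by $1/m$. Consider the evaluation maps
\[
\Phi_n=\sum_{|\omega|<n}\psi_\omega\mathbf e_\omega\colon U\to Z\qquad(n\geq0).
\]
By Theorem~\ref{thm=ext}~(1), the operation $\Ext$ acts coordinatewise. Hence
\[
\Phi_{n+1}=\Ext((R_i\circ\Phi_n)_{i\in I},\phi\,\mathbf e_\emptyset).
\]
Since $\Phi_0=0$, Theorem~\ref{thm=ext}~(3) and induction give $\DD(\Phi_n)\leq1$ for every $n$. As $U$ is perfect, Lemma~\ref{lem=cl} implies
\begin{equation}\label{eq=summable}
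\sum_{\omega\in I^\ast}m^{-|\omega|}|\psi_\omega(g)|^p\leq6\cl_U(g)<\infty\qquad\text{for every }g\in U.
\end{equation}

Put $\Omega_\emptyset=[0,1)$. Inductively, divide $\Omega_\omega$ into $m$ intervals $\Omega_{i\omega}$ ($i\in I$) of equal length. The indicator function $\mathbf 1_{\Omega_\omega}$ has $p$-norm $m^{-|\omega|}$. So the linear map $Z\to L^p$, $\mathbf e_\omega\mapsto\mathbf 1_{\Omega_\omega}$, does not increase $p$-norms. Hence the maps
\[
\nu_n=\sum_{|\omega|<n}\psi_\omega\mathbf 1_{\Omega_\omega}\colon U\to L^p
\]
have defect at most $1$. By \eqref{eq=summable} and the completeness of $L^p$, the limit $\nu(g)=\lim_n\nu_n(g)$ exists for every $g\in U$. The map $\nu$ is odd, and $\DD(\nu)\leq1$.

Since $\sum_{i\in I}\mathbf 1_{\Omega_{i\omega}}=\mathbf 1_{\Omega_\omega}$, the identities \eqref{eq=shift} give $\nu_{n+1}\circ\theta=\nu_n$ and $\nu_{n+1}|_S=\phi$. Letting $n\to\infty$ completes the proof.
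\end{proof}

\section{Proofs of Theorem~\ref{mthm=main} and Theorem~\ref{mthm=ext}}\label{sec=proofs}

\subsection{The group $G_1$}

We do not need $U$ to be finitely presented. Instead we use the finitely presented group $\Lambda=\FF(\Lambda_0)$. Mark $\Lambda_0$ by the identity map, and write $\mu=\mu_{\Lambda_0}$ and $\theta_0=\theta_{\Lambda_0}$. Both are homomorphisms $\Lambda_0\to\Lambda$, and $\mu$ is surjective. Define
\[
G_1=\langle\Lambda,t\mid t\mu(h)t^{-1}=\theta_0(h)\text{ for all }h\in\Lambda_0\rangle.
\]
It suffices to impose the relations for generators of $\Lambda_0$, so $G_1$ is finitely presented.

Let $\bar\Lambda$ be the image of $\Lambda$ in $G_1$. Then $t\bar\Lambda t^{-1}\leq\bar\Lambda$. Hence $N=\bigcup_{n\geq0}t^{-n}\bar\Lambda t^n$ is a perfect normal subgroup, and $G_1=N\rtimes\langle t\rangle$. Let $\chi\colon G_1\to\ZZ$ be the homomorphism with kernel $N$ and $\chi(t)=1$. For $g\in G_1$, put $\bar g=gt^{-\chi(g)}\in N$.

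\begin{lem}\label{lem=G1ext}
The natural map $S\to N$ is injective. Every $\phi\in\mathrm{Q}(S)$ of defect at most $1$ extends to a map $\nu'\colon G_1\to L^p$ with $\DD(\nu')\leq1$.
\end{lem}

\begin{proof}
Let $\rho=\FF(\varpi)\colon\Lambda\to\FF(U)=U$. By naturality, $\rho\circ\mu=\varpi$ and $\rho\circ\theta_0=\theta\circ\varpi$, and $\rho$ is the identity on $S$. So $\rho$ extends, by $t\mapsto t$, to a homomorphism from $G_1$ to the ascending HNN extension
\[
\langle U,t\mid tut^{-1}=\theta(u)\text{ for all }u\in U\rangle.
\]
Since $\theta$ is injective, this group contains $U$. This proves the first assertion.

Take $\nu$ from Theorem~\ref{thm=nu}. Since $\nu\circ\theta=\nu$, the rule $\nu(t^{-n}ut^n)=\nu(u)$ extends $\nu$ to the increasing union $\rho(N)=\bigcup_nt^{-n}Ut^n$. The extension is invariant under conjugation by $t$ and has defect at most $1$. As in the extension of invariant quasimorphisms over a split quotient \cite{KKMM}, we put $\nu'(g)=\nu(\rho(\bar g))$. The identity
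\begin{equation}\label{eq=bar}
\overline{gh}=\bar g\cdot t^{\chi(g)}\bar h\,t^{-\chi(g)}
\end{equation}
shows that $\DD(\nu')\leq1$.
\end{proof}

\begin{lem}\label{lem=growth}
For every $g\in G_1$, we have $\cl_{G_1}(\overline{g^n})=O(n^q)$.
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{eq=N}
\cl_N(u^M)\leq m\cl_N(u)+4mM\qquad\text{for every }u\in N.
\end{equation}
Write $u$ as a product of $\ell=\cl_N(u)$ commutators of $N$. Conjugation by $t$ preserves $\cl_N$, so we may assume that all their entries lie in $\bar\Lambda$. Then $u$ is the image of $\mu(h)$ for some $h\in\Lambda_0$ with $\cl_{\Lambda_0}(h)\leq\ell$. The element $tu^Mt^{-1}$ is the image of $\theta_0(h)^M$. So Proposition~\ref{prop=compress} gives \eqref{eq=N}.

In the rest of the proof, distances refer to the bi-invariant metric $d_{\cl_N}$. Elements that are conjugate in $N$ are at distance at most $1$. Put $\BB=\{[t,y]\mid y\in N\}$. This set has two properties.
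\begin{enumerate}[label=\textup{(\alph*)}]
\item The product of two elements of $\BB$ is within distance $1$ of $\BB$. Indeed, $[t,yy']=[t,y]\,y[t,y']y^{-1}$.
\item For $a\in\ZZ$ and $x\in N$, the element $[t^a,x]$ is within distance $2$ of $\BB$. To see this, put $x_j=t^jxt^{-j}$, so that $[t^a,x]=x_ax_0^{-1}$. If $a\geq1$, put $z=x_{a-1}\cdots x_1$. Then $[t,zx_0]=x_azx_0^{-1}z^{-1}$ is within distance $1$ of $[t^a,x]$. If $a\leq-1$, then $[t^a,x]$ is conjugate to $x_0^{-1}x_a=[t^{-a},x_a^{-1}]$, and the previous case applies.
\end{enumerate}

For $g\in G_1$, let $\lambda(g)$ be the distance from $\bar g$ to $\BB$. Write $\bar g=[t,y]u$ with $\cl_N(u)=\lambda(g)$, and put $a=\chi(g)$. By \eqref{eq=bar},
\[
\overline{g^M}=\prod_{j=0}^{M-1}\bigl([t^{aj},\bar g]\,[t,y]\,u\bigr).
\]
We modify this product in three stages. Replacing each $[t^{aj},\bar g]$ by an element of $\BB$ costs at most $2M$, by (b). Moving the $M$ copies of $u$ to the right end costs at most $M$. Merging the $2M$ elements of $\BB$ into one costs at most $2M$, by (a). So $\overline{g^M}$ is within distance $5M$ of $\BB u^M$. By \eqref{eq=N},
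\[
\lambda(g^M)\leq m\lambda(g)+c_0,\qquad\text{where }c_0=4mM+5M.
\]
As $m\geq2$, induction gives $\lambda(g^{M^j})+c_0\leq m^j(\lambda(g)+c_0)$. The elements of $\BB$ are commutators of $G_1$, and $m\leq M^q$. Hence
\[
\cl_{G_1}\bigl(\overline{g^{M^j}}\bigr)\leq M^{qj}(\lambda(g)+c_0).
\]
Finally, expand $n$ in base $M$. By \eqref{eq=bar}, $\overline{g^n}$ is a product of conjugates of the elements $\overline{g^{M^j}}$ with $M^j\leq n$, each used fewer than $M$ times. Summing the geometric series proves the lemma.
\end{proof}

\subsection{The group $G$}

It remains to remove the infinite cyclic quotient of $G_1$. Let
\[
K=\Bigl\{(g_1,\dots,g_5)\in G_1^5\Bigm|\sum_{j=1}^5\chi(g_j)=0\Bigr\},\qquad G=K\rtimes\Alt(5),
\]
where $\Alt(5)$ permutes the coordinates. We regard $N$, and hence $S$, as a subgroup of $G$ through the first coordinate.

\begin{proof}[Proofs of Theorem~\ref{mthm=main} and Theorem~\ref{mthm=ext}]
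By \cite[Theorem~A]{BHMS}, a subgroup of a direct product of finitely many finitely presented groups is finitely presented if its image in each pair of factors has finite index. The group $K$ surjects onto each pair of factors of $G_1^5$. Hence $K$ and $G$ are finitely presented.

We record two observations.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $g,h\in G_1$, the commutator of $(g,t^{-\chi(g)},1,1,1)$ and $(h,1,t^{-\chi(h)},1,1)$ is $([g,h],1,1,1,1)$. So $\cl_G\leq\cl_{G_1}$ on $N$. Similarly, elements of $N$ that are conjugate in $G_1$ are conjugate in $G$.
\item Let $K_0=K\cap\langle t\rangle^5$, so that $G=N^5K_0\Alt(5)$. Every element of $K_0$ is a product of four commutators $[\tau,k]$ with $\tau\in\Alt(5)$ and $k\in K_0$. Indeed, let $k_{ij}\in K_0$ have $t$ at place $i$ and $t^{-1}$ at place $j$. The elements $k_{i5}$ with $i\leq4$ generate the abelian group $K_0$. Let $i,j,l$ be distinct, and let $\tau$ send $j$ to $i$ and fix $l$. Then $[\tau,k_{jl}^a]=k_{ij}^a$ for every $a\in\ZZ$.
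\end{enumerate}
Since $N$ and $\Alt(5)$ are perfect, (ii) shows that $G$ is perfect.

We prove Theorem~\ref{mthm=main}~(1). For $g=(g_1,\dots,g_5)\in K$, the element $g^n$ is the product of $(\overline{g_1^n},\dots,\overline{g_5^n})$ and an element of $K_0$. So $\cl_G(g^n)=O(n^q)$, by (i), (ii) and Lemma~\ref{lem=growth}. For general $g\in G$, we have $g^{30}\in K$, and the same bound follows.

Next we prove Theorem~\ref{mthm=ext}. Take $\nu'$ from Lemma~\ref{lem=G1ext}, and put
\[
\hat\nu\bigl((g_1,\dots,g_5)\tau\bigr)=\sum_{j=1}^5\nu'(g_j).
\]
The sum is invariant under permutations of the coordinates, so $\DD(\hat\nu)\leq5$. Since $\nu'(1)=0$, we have $\hat\nu|_S=\phi$.

By Lemma~\ref{lem=cl}, it follows that $|\phi(s)|^p=\|\hat\nu(s)\|\leq30\cl_G(s)$ for every $s\in S$. The group $G$ does not depend on $\phi$. Taking the supremum over $\phi$ and using \eqref{eq=Bavard}, we obtain Theorem~\ref{mthm=main}~(2).

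Finally we prove Theorem~\ref{mthm=main}~(3). Let $|\cdot|$ be a conjugation-invariant norm on $G$. It suffices to show that it is bounded on commutators. By (i), every commutator of $N$ is conjugate in $G$ to the image of $\theta_0([h,h'])=\prod_{i\in I}[h,h']_i$ for some $h,h'\in\Lambda_0$. By \eqref{eq=comm}, this is a product of $2m$ conjugates of elements $e_v(h)^{\pm1}$. By Lemma~\ref{lem=displace}, it is a product of $12m$ conjugates of elements of a fixed finite set. So $|\cdot|$ is bounded on the commutators of $N$, and hence on those of $N^5$. By (ii), every element of $G$ lies within a bounded $|\cdot|$-distance of $N^5$. For a bi-invariant metric, the commutator map is $2$-Lipschitz in each variable. Therefore $|\cdot|$ is bounded on all commutators of $G$.
\end{proof}

\section{Applications of the main theorems}\label{sec=appl}

Let $S=\Alt(5)\ast\Alt(5)$. This group is finitely presented, perfect and non-elementary hyperbolic. So $\mathrm{Q}(S)$ is infinite dimensional \cite{EF}, and by \eqref{eq=Bavard} there is $s\in S$ with $\scl_S(s)>0$. Let $G$ be the group of Theorem~\ref{mthm=main}.

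\begin{proof}[Proof of Theorem~\ref{thm=digest}]
Since $\scl_S(s^n)=n\scl_S(s)$, Theorem~\ref{mthm=main}~(1) and (2) give the bounds on $\cl_G(s^n)$. Item (1) also gives $\scl_G\equiv0$. As $G$ is perfect, \eqref{eq=Bavard} implies $\mathrm{Q}(G)=0$. Every real quasimorphism is at bounded distance from a homogeneous one \cite[Lemma~2.21]{Calegari}, so it is bounded.
\end{proof}

The metric $d_{\cl_G}$ is bi-invariant and has infinite diameter. So $G$ answers both parts of Problem~\ref{prob=BIP}.

\begin{proof}[Proof of Corollary~\ref{cor=bq}]
The first assertion follows from Theorem~\ref{mthm=main}~(1) and (3). Let $|\cdot|$ be the conjugation-invariant word norm for a finite generating set, and let $c_1$ be the maximum of $\cl_G$ on this set. Then $\cl_G\leq c_1|\cdot|$. Hence $\langle s\rangle$ is unbounded, although $\mathrm{Q}(G)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor=asdim}]
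We have already seen that $\mathrm{Q}(G)=0$. Let $\ell\in\NN$. Since $S$ is perfect and $\dim\mathrm{Q}(S)\geq\ell$, \cite[Subsection~4.2]{KKMMM} provides a map $\ZZ^\ell\to S$ that is a quasi-isometric embedding both for $d_{\cl_S}$ and for $d_{\scl_S}(g,h)=\scl_S(g^{-1}h)$. On $S$, Theorem~\ref{mthm=main}~(2) gives
\[
\tfrac1{30}(2d_{\scl_S})^p\leq d_{\cl_G}\leq d_{\cl_S}.
\]
So $\ZZ^\ell$ embeds coarsely in $(G,d_{\cl_G})$. Asymptotic dimension is monotone under coarse embeddings, and $\asdim\ZZ^\ell=\ell$ \cite[Chapter~9]{Roe}. Since $\ell$ is arbitrary, the corollary follows.
\end{proof}

\begin{rem}
Our groups are not simple, and we do not determine the exact growth rate of $\cl_G(s^n)$. Burago, Ivanov and Polterovich also asked for a group with finite abelianization and $\scl\equiv0$ that carries a conjugation-invariant norm with non-zero stabilization. Infinitely generated examples are given in \cite{BK,Kawasaki}. By Corollary~\ref{cor=bq}, our groups are not of this kind, and we do not address the finitely presented case of that question.
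\end{rem}

\end{document}
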